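\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\diam{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\title[Small ball probabilities]{Small ball probabilities of inhomogeneous random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kolmogorov--Rogozin inequality, with an absolute constant, for products of arbitrary independent isometries of a Hilbert space. It yields the diffusive small ball bound for inhomogeneous random walks on every infinite finitely generated group. We also obtain a polynomial bound for isometries of normed spaces and CAT(0) spaces.
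\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a separable metric space. A \emph{random isometry} is a random distance preserving bijection $X$ of $M$ such that $Xu$ is measurable for each $u\in M$. Its concentration function is
$$Q(X,r):=\sup_{u,v\in M}\P\big(d(Xu,v)\le r\big).$$
We wish to bound $Q(X_n\cdots X_1,r)$ when $X_1,\dots,X_n$ are independent. The steps need not commute, and their laws may be unrelated.

For translations this is the original problem of Littlewood and Offord. By Erd\H{o}s \cite{Er} and Kleitman \cite{Kl}, a randomly signed sum of $n$ vectors of norm at least one lies in a given open unit ball with probability $O(n^{-1/2})$. The form for general laws and radii is the following.

\begin{theorem}[Kolmogorov--Rogozin]\label{theorem:KR}
Let $X_1,\dots,X_n$ be independent random translations of a Hilbert space, and let $0<r_i\le r$. Then, with an absolute constant $C$,
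\begin{equation}\label{eqn:KR}
Q(X_n\cdots X_1,r)\le Cr\Big(\sum_{i=1}^n r_i^2\big(1-Q(X_i,r_i)\big)\Big)^{-1/2}.
\end{equation}
\end{theorem}

See Rogozin \cite{Ro} and Esseen \cite{Es} for the real line, and Siegel \cite{Si} for dimension-free bounds.

\subsection{Non-abelian results}
Non-abelian Littlewood--Offord theory has mainly dealt with atoms, which is the case $r=0$. Tiep and Vu \cite{TV} proved the bound $O(n^{-1/2})$ for matrices of large order. Nguyen \cite{Ng} took up inhomogeneous walks in general groups and their inverse problem, and Ju\v{s}kevi\v{c}ius and \v{S}emetulskis \cite{JS} found the optimal forward inequality. Becker and Breuillard \cite{BB} proved exponential bounds for points and subvarieties of linear groups, and raised the question of treating neighborhoods.

For balls, the sharp estimates that we know of concern identically distributed steps. For isometries of $\R^k$ there are local limit theorems under moment and non-degeneracy assumptions, due to Varj\'u \cite{Va} (see also \cite{DH}). For general groups, Lee, Peres and Smart \cite{LPS}, building on \cite{LP}, proved the next result; a closely related martingale estimate is in \cite{AZ}. We write $B(r)$ for the ball of radius $r$ about the identity in the word metric.

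\begin{theorem}[Lee--Peres--Smart]\label{theorem:LPS}
Simple random walk on a Cayley graph of degree $k$ of an infinite amenable group lies in $B(r)$, $r\ge1$, at time $n$ with probability $O(k^{10}\,r\sqrt{k/n})$.
\end{theorem}

Their theorem covers vertex-transitive graphs as well. Its proof maps the walk to a martingale with bounded increments by a harmonic embedding, which depends on the step law. Hutchcroft \cite{Hu} obtained stronger decay under regularity assumptions on the spectral profile of the group.

Our main result is that Theorem \ref{theorem:KR} does not need commutativity.

\begin{theorem}[forward Kolmogorov--Rogozin for isometries]\label{theorem:main}
Inequality \eqref{eqn:KR} holds, with an absolute constant, for arbitrary independent random isometries $X_1,\dots,X_n$ of a separable real Hilbert space and all $0<r_i\le r$.
\end{theorem}

There is no assumption on moments, symmetry, discreteness or dimension. Translations show that the bound is optimal up to the constant. To our knowledge the statement is new already for rigid motions of $\R^3$. It has the following consequence for abstract groups.

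\begin{theorem}[forward Littlewood--Offord for word metrics]\label{theorem:groups}
Let $G$ be an infinite group with a finite symmetric generating set $S$. Let $X_1,\dots,X_n$ be independent random elements of $G$, and suppose that for some $a_i,b_i\in G$ and $p_i\ge0$,
$$\P(X_i=a_isb_i)\ge p_i\quad\text{for all }s\in S.$$
Then for all $r\ge1$,
$$\sup_{g,h\in G}\P\big(X_n\cdots X_1\in gB(r)h\big)\le \frac{Cr}{\sqrt{p_1+\dots+p_n}}.$$
The constant $C$ is absolute if $G$ does not have property (T), in particular if $G$ is amenable. Otherwise it depends only on $G$ and $S$.
\end{theorem}

The remaining mass of each $X_i$ is unrestricted, and so are the elements $a_i,b_i$. Taking $p_i=1/k$ removes the factor $k^{10}$ from Theorem \ref{theorem:LPS}. The resulting bound $O(r\sqrt{k/n})$ has the right order in all three parameters, as one sees on $\Z\times F$ with $F$ finite and $S$ consisting of $F$ and $\pm1\in\Z$.

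Beyond Hilbert space we prove the following weaker inequality.

\begin{theorem}[forward Littlewood--Offord for normed and CAT(0) spaces]\label{theorem:normed}
Let $M$ be a separable real normed space or a separable complete CAT(0) space. For independent random isometries $X_1,\dots,X_n$ of $M$ and $r>0$,
$$Q(X_n\cdots X_1,r)\le C\Big(\sum_{i=1}^n\big(1-Q(X_i,3r)\big)\Big)^{-1/7},$$
where $C$ is absolute.
\end{theorem}

We have not been able to reach the exponent $1/2$ in this generality.

\subsection{Method of proof}
The usual proofs of Theorem \ref{theorem:KR} either multiply characteristic functions, or condition each step to take two values and apply Sperner's lemma. The first method needs commutativity. The second also fails for isometries. In a torsion group of isometries, any two elements $a,a'$ agree at a fixed point of $a^{-1}a'$, so every two-valued step has $Q=1$. Yet Theorem \ref{theorem:main} has to apply to such groups, because Theorem \ref{theorem:groups} includes infinite amenable torsion groups.

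We prove an inverse statement instead. Throughout, $X'$ denotes an independent copy of $X$.

\begin{theorem}[inverse Littlewood--Offord for isometries]\label{theorem:inverse}
Let $X_1,\dots,X_n$ be independent random isometries of a separable real Hilbert space $H$, let $r>0$, and assume that $Q(X_n\cdots X_1,r)\ge\rho>0$. Then there are points $u_1,\dots,u_n\in H$ such that
\begin{equation}\label{eqn:inverse}
\sum_{i=1}^n\E\min\Big\{\frac{|X_iu_i-X_i'u_i|^2}{r^2},\,1\Big\}=O(\rho^{-2}).
\end{equation}
\end{theorem}

Conditioning on $X_i'$ gives $\P(|X_iu_i-X_i'u_i|\le r_i)\le Q(X_i,r_i)$. So the $i$-th term of \eqref{eqn:inverse} is at least $(r_i/r)^2(1-Q(X_i,r_i))$, and Theorem \ref{theorem:main} follows. A square sum estimate of a similar kind, for atoms and in terms of nilprogressions, is conjectured in \cite[Section 4]{Ng}. Theorem \ref{theorem:inverse} involves all $n$ steps, but it gives information only when $\rho$ is larger than $n^{-1/2}$.

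\begin{example}
The following cases explain the form of our statements.
\begin{itemize}
\item The supremum over $u$ in the definition of $Q$ is needed. Uniform rotations of the plane about a fixed center spread every distant point, but their products spread it no further.

\item It may be necessary to group the steps. Let $X_i$ be the identity of $\R$ or the reflection about $i$, with equal probabilities. Then $Q(X_i,0)=1$, but $Q(X_{i+1}X_i,1/2)\le 3/4$, so Theorem \ref{theorem:main} applied to pairs gives $Q(X_n\cdots X_1,1)=O(n^{-1/2})$. This is sharp. The integers $Y_i=X_i\cdots X_1(0)-i$ satisfy $Y_i=\pm(Y_{i-1}-1)$, so $\E Y_n^2=n$ and the product has an atom of mass $\gg n^{-1/2}$. As the reflections are distinct, the S\'ark\"ozy--Szemer\'edi type bound $n^{-1+\delta}$ stated in \cite{Ng} requires a further hypothesis. We use no result of that paper.

\item The linear dependence on $r$ in \eqref{eqn:KR} fails in general normed spaces. The free group $F_2$ acts on the hyperplane $\{f\in\ell^1(F_2):\sum f=1\}$, and by non-amenability it has no almost fixed points. If the $X_i$ are uniform on the four standard generators, the midpoint argument of Section \ref{section:groups} gives $Q(X_i,c)\le3/4$ for some $c>0$. But the point masses form an orbit of diameter $2$, so $Q(X_n\cdots X_1,2)=1$.
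\end{itemize}
\end{example}

The proof of Theorem \ref{theorem:inverse} has three steps.
\begin{enumerate}
\item We encode a measure on $H$ by a positive operator of trace one, built from the Gaussian kernel. Its Hilbert--Schmidt norm decreases along the walk, like the $\ell^2$ norm in \cite{Ng}.
\item If one step barely decreases this norm, then it almost preserves a spectral projection. We show that it then almost preserves a point, the center of that projection. This is the main step.
\item We sum the resulting Nash type inequality. Its regularity hypothesis is met by working at an extremal radius and time interval.
\end{enumerate}
Several tools in the second step are borrowed. Averaging over a spectral threshold goes back to Connes \cite{Co}, and the identities for two projections can be found in \cite{ASS}. The center of a projection is modeled on the polarization of a system of electrons. Theorem \ref{theorem:normed} has a separate proof, by an exchange argument in the spirit of \cite{Kl} and of Maak's construction of Haar measure by matchings.

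{\bf Notation.} We write $A=O(B)$, $A\ll B$ or $B\gg A$ if $|A|\le CB$, with $C$ absolute unless a dependence is shown by a subscript. The norm of $H$ is $|\cdot|$. For operators, $\|\cdot\|$ is the operator norm, $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $[A,B]=AB-BA$. We use freely that bijective isometries of real normed spaces are affine.

Sections \ref{section:1}, \ref{section:2} and \ref{section:3} carry out the three steps. Theorem \ref{theorem:groups} is deduced in Section \ref{section:groups}, and Theorem \ref{theorem:normed} is proved in Section \ref{section:normed}.

\section{Proof of Theorem \ref{theorem:inverse}: first step}\label{section:1}

Let $(Z(\xi))_{\xi\in H}$ be the centered Gaussian process with covariance $\langle\xi,\xi'\rangle$, defined on an auxiliary probability space $\Omega$. For $v\in H$ put
$$e_v:=\exp\big(Z(v)-|v|^2\big)\in L^2(\Omega).$$
These are unit vectors, and
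$$\langle e_u,e_v\rangle=e^{-|u-v|^2/2}.$$
Hence each isometry $g$ of $H$ defines an orthogonal operator $U_g$ on their closed span, by $U_ge_v=e_{gv}$. We will also use the standard Gaussian shift formula: for $|\xi|=1$,
\begin{equation}\label{eqn:shift}
Z(\xi)\sim N\big(\langle\xi,u+v\rangle,1\big)\quad\text{under the density }\ e_ue_v/\langle e_u,e_v\rangle.
\end{equation}

For a Borel probability measure $\nu$ on $H$ define
$$\Gamma_\nu:=\int e_v\otimes e_v\,d\nu(v),\qquad I(\nu):=\|\Gamma_\nu\|_2^2,\qquad L(\nu):=\sup_{v\in H}\int e^{-|u-v|^2/4}\,d\nu(u).$$
The operator $\Gamma_\nu$ is positive and has trace one. It satisfies $\Gamma_{g\nu}=U_g\Gamma_\nu U_g^{-1}$ and
\begin{equation}\label{eqn:HS}
\tr(\Gamma_\nu\Gamma_{\nu'})=\iint e^{-|u-v|^2}\,d\nu(u)\,d\nu'(v).
\end{equation}
Let $X*\nu$ be the law of $XY$, where $Y$ has law $\nu$ and is independent of $X$. Then $\Gamma_{X*\nu}=\E\,\Gamma_{X\nu}$, and $\|\Gamma_{X\nu}\|_2=\|\Gamma_\nu\|_2$ for every value of $X$. The variance identity in the Hilbert--Schmidt norm therefore reads
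\begin{equation}\label{eqn:drop}
I(\nu)-I(X*\nu)=\tfrac12\,\E\|\Gamma_{g\nu}-\Gamma_\nu\|_2^2,\qquad g:=(X')^{-1}X.
\end{equation}
In particular $I$ does not increase along the walk.

Next we attach a point of $H$ to each unit vector that is a finite sum $\varphi=\sum c_ue_u$:
$$b(\varphi):=\sum_{u,v}c_uc_v\langle e_u,e_v\rangle\,\frac{u+v}2.$$
By \eqref{eqn:shift},
\begin{equation}\label{eqn:b}
\langle\xi,b(\varphi)\rangle=\big\langle \tfrac12Z(\xi)\varphi,\varphi\big\rangle,
\end{equation}
so $b(\varphi)$ depends only on $\varphi$. The coefficients $c_uc_v\langle e_u,e_v\rangle$ add up to one, and isometries are affine. Thus
\begin{equation}\label{eqn:equivariant}
b(U_g\varphi)=g\,b(\varphi).
\end{equation}

The next lemma says that $\Gamma_\nu$ almost commutes with each coordinate of $H$.

\begin{lemma}\label{lemma:commutator}
Let $\nu$ be finitely supported. Let $V$ be the span of finitely many vectors $e_v$, including all those with $v\in\supp\nu$, and let $\Pi$ be the orthogonal projection onto $V$. For a unit vector $\xi\in H$ define the symmetric operator $x$ on $V$ by $x\varphi:=\Pi(\frac12Z(\xi)\varphi)$. Then, as operators on $V$,
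$$\|\Gamma_\nu\|\le L(\nu)\qquad\text{and}\qquad\|[x,\Gamma_\nu]\|\le2L(\nu).$$
\end{lemma}

\begin{proof}
Put $h_v:=(\frac12Z(\xi)-\langle\xi,v\rangle)e_v$. By \eqref{eqn:shift},
$$\langle h_u,h_v\rangle=\tfrac14\big(1-\langle\xi,u-v\rangle^2\big)e^{-|u-v|^2/2}.$$
Since $(1+s^2)/4\le e^{s^2/4}$, both $|\langle h_u,h_v\rangle|$ and $\langle e_u,e_v\rangle$ are at most $e^{-|u-v|^2/4}$. Define $T,T_1:L^2(\nu)\to L^2(\Omega)$ by
$$Ta:=\int a(v)e_v\,d\nu(v),\qquad T_1a:=\int a(v)h_v\,d\nu(v).$$
Schur's test for the kernels of $T^*T$ and $T_1^*T_1$ gives $\|T\|^2,\|T_1\|^2\le L(\nu)$. As $\Gamma_\nu=TT^*$, the first bound follows. For the second, note that $xe_v=\langle\xi,v\rangle e_v+\Pi h_v$ for $v\in\supp\nu$. The first summand cancels in the commutator, which leaves
$$[x,\Gamma_\nu]=\Pi T_1T^*-TT_1^*\Pi.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{theorem:inverse}: second step}\label{section:2}

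For a random isometry $X$ put
$$D(X):=\inf_{u\in H}\E\min\{|Xu-X'u|^2,1\}.$$
In this section we show that $D(X)$ bounds the decrease in \eqref{eqn:drop} from below.

\begin{theorem}[Nash inequality]\label{theorem:Nash}
Let $q>0$ and $K\ge1$. Let $\nu$ be a probability measure on $H$ with $I(\nu)\ge q$ and $L(\nu)\le Kq$. Then for every random isometry $X$,
$$I(\nu)-I(X*\nu)\gg K^{-6}q^3D(X).$$
\end{theorem}

We must produce an almost fixed point from an almost invariant operator. The mean of $\nu$ will not do, because a small mass moved very far changes it by a large amount. Projections are more rigid, as the next lemma shows.

\begin{lemma}\label{lemma:projections}
Let $P,P'$ be orthogonal projections on a finite dimensional Euclidean space with $\|P'-P\|_2\le1/2$. Then for every operator $x$,
$$\big|\tr\big((P'-P)x\big)\big|\le\|P'-P\|_2\,\big(\|[x,P]\|_2+\|[x,P']\|_2\big).$$
\end{lemma}

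\begin{proof}
Put $A:=P'-P$ and $B:=1-P-P'$. Expanding gives $AB=-BA$ and $A^2+B^2=1$. So $B$ is invertible, $\|B^{-1}\|\le2$, and $BAB^{-1}=-A$. Therefore
$$\tr\big(AB^{-1}[B,x]\big)=\tr(Ax)-\tr(BAB^{-1}x)=2\tr(Ax).$$
The left side has absolute value at most $2\|A\|_2\|[B,x]\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Nash}]
We may assume that $\nu$ is finitely supported. Indeed, let $Y$ have law $\nu$, and let $Y_j\to Y$ almost surely, where $Y_j$ takes finitely many values and has law $\nu_j$. Our kernels are bounded and Lipschitz, so $I(\nu_j)$, $L(\nu_j)$ and $I(X*\nu_j)$ converge to the same quantities for $\nu$. We can then apply the finite case with $q/2$ and $4K$.

Write $\Gamma:=\Gamma_\nu$, $g:=(X')^{-1}X$ and
$$\Gamma':=\Gamma_{g\nu},\qquad\mathcal E:=\E\|\Gamma'-\Gamma\|_2^2.$$
By \eqref{eqn:drop}, it is enough to find a deterministic point $m\in H$ with
\begin{equation}\label{eqn:goal}
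\E\min\{|gm-m|^2,1\}\ll K^6q^{-3}\mathcal E.
\end{equation}

Let $\lambda_i$ be the non-zero eigenvalues of $\Gamma$, with orthonormal eigenvectors $\varphi_i$. Put $a_i:=\E\|(\Gamma'-\Gamma)\varphi_i\|^2$, so that $\sum a_i\le\mathcal E$. We first choose a spectral threshold.

\begin{claim}\label{claim:threshold}
There is $t\in[q/4,q/2]$ such that
$$\sum_{\lambda_i>t}\frac1{(\lambda_i-t)^2}\ll q^{-4}\qquad\text{and}\qquad\sum_{\lambda_i>t}\frac{a_i}{(\lambda_i-t)^2}\ll q^{-3}\mathcal E.$$
\end{claim}

\begin{proof}
As $\sum\lambda_i=1$, at most $4/q$ eigenvalues exceed $q/4$. Remove from $[q/4,q/2]$ all points within $q^2/64$ of one of them. The remaining set has length at least $q/8$. For each $\lambda_i>q/4$, the average of $(\lambda_i-t)^{-2}$ over this set is at most
$$\frac8q\cdot2\int_{q^2/64}^\infty\frac{ds}{s^2}=2^{10}q^{-3}.$$
So the two sums have averages $O(q^{-4})$ and $O(q^{-3}\mathcal E)$. By Markov's inequality there is a $t$ at which neither exceeds three times its average.
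\end{proof}

Let $P$ be the spectral projection of $\Gamma$ for $(t,\infty)$, and let $k$ be its rank. The eigenvalues up to $q/2$ contribute at most $q/2$ to $\sum\lambda_i^2=I(\nu)\ge q$. Every eigenvalue is at most $Kq$, by Lemma \ref{lemma:commutator}. Hence
\begin{equation}\label{eqn:rank}
k\ge\frac1{2K^2q}.
\end{equation}
We take
$$m:=\frac1k\sum_{\lambda_i>t}b(\varphi_i).$$

The spectral projection of $\Gamma'$ for $(t,\infty)$ is $P':=U_gPU_g^{-1}$. If $\lambda_i>t$, then
$$\|(\Gamma'-\Gamma)\varphi_i\|=\|(\Gamma'-\lambda_i)\varphi_i\|\ge(\lambda_i-t)\|(1-P')\varphi_i\|.$$
Since $P$ and $P'$ have the same rank, Claim \ref{claim:threshold} gives
\begin{equation}\label{eqn:PP}
\E\|P'-P\|_2^2=2\sum_{\lambda_i>t}\E\|(1-P')\varphi_i\|^2\ll q^{-3}\mathcal E.
\end{equation}

Now fix a value of $g$ with $\|P'-P\|_2\le1/2$, and a unit vector $\xi\in H$. Let $V$ be the span of the vectors $e_v$ and $e_{gv}$ with $v\in\supp\nu$, and let $x$ be the operator of Lemma \ref{lemma:commutator}. We regard $\Gamma,\Gamma',P,P'$ as operators on $V$. By \eqref{eqn:b} and \eqref{eqn:equivariant},
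\begin{equation}\label{eqn:trace}
k\langle\xi,gm-m\rangle=\tr\big((P'-P)x\big).
\end{equation}
We have $(\lambda_i-\Gamma)x\varphi_i=[x,\Gamma]\varphi_i$. So for $\lambda_i>t$, Lemma \ref{lemma:commutator} gives
$$(\lambda_i-t)\|(1-P)x\varphi_i\|\le2Kq.$$
As $x$ is symmetric, it follows from Claim \ref{claim:threshold} that
$$\|[x,P]\|_2^2=2\sum_{\lambda_i>t}\|(1-P)x\varphi_i\|^2\ll K^2q^{-2}.$$
The same bound holds for $P'$, because $\Gamma'$ has the same eigenvalues as $\Gamma$ and $L(g\nu)=L(\nu)$. Lemma \ref{lemma:projections}, \eqref{eqn:rank} and \eqref{eqn:trace} now yield
$$|\langle\xi,gm-m\rangle|\ll K^3\|P'-P\|_2.$$
Taking the supremum over $\xi$, we obtain
$$\min\{|gm-m|^2,1\}\ll K^6\|P'-P\|_2^2.$$
This is trivially true also when $\|P'-P\|_2>1/2$. Taking expectations and using \eqref{eqn:PP} proves \eqref{eqn:goal}.
\end{proof}

\section{Proof of Theorem \ref{theorem:inverse}: third step}\label{section:3}

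In high dimension $L(\nu)$ can be far larger than $I(\nu)$, so Theorem \ref{theorem:Nash} cannot be applied with bounded $K$ at an arbitrary scale. We apply it where the desired inequality is closest to failing.

Rescale so that $r=1$. For an interval $J=\{a,\dots,b\}\subset\{1,\dots,n\}$ and $R\ge1$, put $X_J:=X_b\cdots X_a$ and
$$\tau(J):=\sum_{i\in J}D(X_i),\qquad p(J,R):=\sup_{u,v\in H}\E\,e^{-|X_Ju-v|^2/R^2}.$$
The value of $p(J,R)$ is unchanged if $X_J$ is replaced by its inverse. By conditioning on the added steps, it does not increase when $J$ is enlarged. Define
$$\Lambda:=\sup_{J,\ R\ge1}\frac{p(J,R)\sqrt{\tau(J)}}R\le\sqrt n.$$

\begin{lemma}\label{lemma:extremal}
We have $\Lambda=O(1)$.
\end{lemma}

\begin{proof}
We may assume $\Lambda\ge8$. Choose $J,R,u,v$ such that, with $\tau:=\tau(J)>0$ and $q:=\Lambda R/\sqrt\tau$,
\begin{equation}\label{eqn:extremal}
\E\,e^{-|X_Ju-v|^2/R^2}\ge q/2.
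\end{equation}
Then $q\le2$, so $\tau\ge16$. Since $D(X_i)\le1$, we can cut $J$ into consecutive intervals $J_1<J_2<J_3$ with $\tau(J_l)\ge\tau/4$ for each $l$. By the definition of $\Lambda$,
\begin{equation}\label{eqn:pieces}
p(J_l,R)\le2q,\qquad p(J_l,2R)\le4q.
\end{equation}

For the rest of the proof, $\Gamma$, $I$ and $L$ are formed with the norm $|\cdot|/R$. The analogue of $D(X_i)$ for this norm is at least $D(X_i)/R^2$, as $R\ge1$. For $i\in J$ let $\nu_i$ be the law of $X_i\cdots X_{\min J}u$. Put $i_1:=\max J_1$ and $i_2:=\max J_2$, and let $\nu'$ be the law of $X_{J_3}^{-1}v$. By \eqref{eqn:HS} and \eqref{eqn:pieces},
$$I(\nu_{i_1})\le2q,\qquad I(\nu')\le2q,\qquad L(\nu_i)\le4q\quad(i_1\le i\le i_2).$$
The left side of \eqref{eqn:extremal} equals $\tr(\Gamma_{\nu_{i_2}}\Gamma_{\nu'})$. By Cauchy--Schwarz, $q^2/4\le 2q\,I(\nu_{i_2})$. As $I$ does not increase along the walk,
$$I(\nu_i)\ge q/8\qquad(i_1\le i\le i_2).$$
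Thus Theorem \ref{theorem:Nash} applies to every step in $J_2$, with parameters $q/8$ and $K=32$. Summing over these steps,
$$2q\ge I(\nu_{i_1})-I(\nu_{i_2})\gg\frac{q^3\,\tau(J_2)}{R^2}\ge\frac{q\Lambda^2}4.\qedhere$$
\end{proof}

Now take $J=\{1,\dots,n\}$. We have $\rho\le Q(X_J,1)\le e\,p(J,1)$, so Lemma \ref{lemma:extremal} gives
$$\sum_{i=1}^nD(X_i)\ll\rho^{-2}.$$
Choose $u_i$ attaining the infimum in $D(X_i)$ to within $1/n$. Since $\rho\le1$, this proves \eqref{eqn:inverse}. Theorems \ref{theorem:inverse} and \ref{theorem:main} are proved. \qed

\section{The Littlewood--Offord bound for word metrics}\label{section:groups}

To prove Theorem \ref{theorem:groups} we need the following result of Mok and of Korevaar and Schoen. We quote it from Shalom \cite[Theorem 6.1]{Sh}, where it is expressed as the non-vanishing of reduced cohomology.

\begin{theorem}\label{theorem:action}
Let $G$ be generated by a finite set $S$. If $G$ does not have property (T), then it acts by isometries on a real Hilbert space $H$ in such a way that
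$$\inf_{u\in H}\max_{s\in S}|su-u|>0.$$
\end{theorem}

Put $\tau:=\sum p_i$ and $X:=X_n\cdots X_1$. Suppose first that $G$ does not have property (T), and take such an action. By passing to the closed affine span of an orbit, we may assume that $H$ is separable. Rescale so that the infimum equals $1$, and choose $o\in H$ with $|so-o|\le2$ for all $s\in S$.

For any $u,v\in H$ there is $s\in S$ with $|su-v|>1/2$. Otherwise, by the symmetry of $S$, we would have both $|su-v|\le1/2$ and $|sv-u|\le1/2$ for all $s\in S$. Every generator would then move the midpoint $(u+v)/2$ by at most $1/2$, which is impossible. Applying this to the points $b_iu$ and $a_i^{-1}v$ gives
$$Q(X_i,1/2)\le1-p_i.$$
If $X\in gB(r)h$, then $|Xh^{-1}o-go|\le2r$. So by Theorem \ref{theorem:main},
$$\P\big(X\in gB(r)h\big)\le Q(X,2r)\ll r/\sqrt\tau.$$

Now suppose that $G$ has property (T). Being infinite, it is not amenable. By Kesten's theorem, convolution with the uniform measure on $S$ has norm $1-\gamma<1$ on $\ell^2(G)$. The law of $X_i$ dominates $p_i$ times a two-sided translate of this measure, so its convolution operator has norm at most $1-\gamma p_i$. Every atom of $X$ therefore has mass at most $e^{-\gamma\tau}$, and
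$$\P\big(X\in gB(r)h\big)\le(|S|+1)^re^{-\gamma\tau}.$$
If $r\log(|S|+1)\le\gamma\tau/2$, this is at most $e^{-\gamma\tau/2}\ll_{G,S}\tau^{-1/2}$. Otherwise $r/\sqrt\tau\ge\sqrt{r/\tau}\gg_{G,S}1$, and there is nothing to prove. \qed

\section{Proof of Theorem \ref{theorem:normed}}\label{section:normed}

We use only one property of $M$. Every finitely supported probability measure on $M$ has a barycenter, and the barycenter map commutes with isometries and is $1$-Lipschitz for the Wasserstein distance $W_1$. In a normed space it is the mean. For complete CAT(0) spaces see \cite[Theorem 6.3]{St}.

Rescale so that $r=1$. Given a finite set $A\subset M$, a subset $E\subset A$ and an isometry $g$, write
$$E^g:=\{v\in A:\ d(v,gu)\le2\text{ for some }u\in E\}.$$
The next lemma takes the place of the center of a projection.

\begin{lemma}\label{lemma:clusters}
Let $\sigma$ be a finite measure on a set $A$ of at most $N$ points, with an atom of mass at least $1$. Put $\eps:=1/(200N^2)$. Then there is $m\in M$ such that $d(gm,m)\le3$ for every isometry $g$ satisfying
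\begin{equation}\label{eqn:Hall}
\sigma(E)\le\sigma(E^h)+\eps\qquad\text{for all }E\subset A\text{ and }h\in\{g,g^{-1}\}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j\le2N$, call $E\subset A$ a \emph{$j$-lump} if $\diam E\le4j$ and $\sigma(E)\ge1-j\eps$. Join two $j$-lumps $E,E'$ if $\diam(E\cup E')\le16N+4j$. A \emph{$j$-cluster} is the union of the lumps in one connected component of this graph.

Intersecting $j$-lumps are joined, so the $j$-clusters are disjoint. There is at least one, because of the heavy atom. Each has mass at least $1/2$. Any two points of a cluster are connected by a chain of distinct points of $A$ with steps at most $24N$, so its diameter is at most $24N^2$.

Every $j$-cluster lies in a $(j+1)$-cluster. Consider twice the number of points covered by the $j$-clusters, minus the number of $j$-clusters. This integer lies in $[1,2N-1]$, and it increases strictly whenever the family of clusters changes. Hence for some $j<2N$ the $j$-clusters and the $(j+1)$-clusters form the same family $\mathcal C$. For $C\in\mathcal C$ put $\sigma_C:=\sigma|_C/\sigma(C)$. Let $m$ be the barycenter of
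$$\bar\sigma:=\frac1{|\mathcal C|}\sum_{C\in\mathcal C}\sigma_C.$$

Let $g$ satisfy \eqref{eqn:Hall}, and let $h\in\{g,g^{-1}\}$. The map $E\mapsto E^h$ sends $j$-lumps to $(j+1)$-lumps, and joined pairs to joined pairs. So for $C\in\mathcal C$ the set $C^h$ is non-empty and lies in a single cluster $\pi_h(C)\in\mathcal C$. The set $(C^g)^{g^{-1}}$ meets $C$, so $\pi_{g^{-1}}\pi_g$ is the identity. Thus $\pi_g$ permutes $\mathcal C$.

Let $C':=\pi_g(C)$. By \eqref{eqn:Hall} we have $|\sigma(C)-\sigma(C')|\le\eps$. By \eqref{eqn:Hall} and the max-flow min-cut theorem, all but $\eps$ of the mass of $g(\sigma|_C)$ can be matched with mass of $\sigma|_{C'}$ at distance at most $2$. Dividing by $\max\{\sigma(C),\sigma(C')\}$, we match all but $4\eps$ of $g\sigma_C$ with $\sigma_{C'}$. The rest has to travel at most $\diam C+2+\diam C'\le50N^2$. Therefore
$$W_1(g\sigma_C,\sigma_{C'})\le2+200\eps N^2=3.$$
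Averaging over $C$ gives $d(gm,m)\le W_1(g\bar\sigma,\bar\sigma)\le3$.
\end{proof}

Fix $u_0,v_0\in M$ with $\rho:=\P(d(X_n\cdots X_1u_0,v_0)\le1)>0$. Put $\lambda:=\rho/2$ and $N:=\lfloor1/\lambda\rfloor$. For $0\le i\le n$ let
$$f_i(v):=\P\big(d(X_i\cdots X_1u_0,v)\le1\big),$$
so that $f_i(v)=\E f_{i-1}(X_i^{-1}v)$. Call a finite set \emph{separated} if its points are at mutual distance greater than $2$. On such a set the values of $f_i$ sum to at most $1$. Define
$$\Phi_i:=\sup_{A\text{ separated}}\ \sum_{v\in A}\big(f_i(v)/\lambda-1\big)_+^2.$$
By convexity $\Phi_i\le\Phi_{i-1}$. Also $\Phi_0\le\lambda^{-2}$ and $\Phi_n\ge1$.

\begin{claim}\label{claim:step}
With $\theta:=1/(2000N^3)$, we have
$$1-Q(X_i,3)\le\theta^{-2}\big(1-\Phi_i/\Phi_{i-1}\big).$$
\end{claim}

\begin{proof}
Write $\Phi:=\Phi_{i-1}$. We may assume $\Phi_i>\Phi/2$. Let $A$ be a separated set on which $y:=f_i/\lambda-1$ is positive and $\|y\|^2\ge\Phi/2$, where the norm is that of $\ell^2(A)$. Then $|A|\le N$, and $\|y\|^2$ can be taken arbitrarily close to $\Phi_i$.

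For an isometry $a$ and $v\in A$ put $y_a(v):=(f_{i-1}(a^{-1}v)/\lambda-1)_+$. The set $a^{-1}A$ is separated, so $\|y_a\|^2\le\Phi$. Consider the sum of two non-negative terms
$$\Delta(a):=\|y_a-y\|^2+\big(\Phi-\|y_a\|^2\big)=\Phi+\|y\|^2-2\langle y_a,y\rangle.$$
Since $\E y_{X_i}\ge y$ pointwise, $\E\Delta(X_i)\le\Phi-\|y\|^2$. Call $a$ \emph{typical} if $\Delta(a)\le\theta^2\Phi$. By Markov's inequality,
\begin{equation}\label{eqn:typical}
\P(X_i\text{ is not typical})\le\theta^{-2}\big(1-\|y\|^2/\Phi\big).
\end{equation}
For typical $a$, Cauchy--Schwarz gives $\sum_A|y_a^2-y^2|\le2\theta\Phi$.

Let $a,a'$ be typical, let $g:=a'a^{-1}$, and let $E\subset A$. By the definition of $E^g$, the sets $a^{-1}E$ and $(a')^{-1}(A\setminus E^g)$ are disjoint and their union is separated. So
$$\sum_Ey_a^2+\sum_{A\setminus E^g}y_{a'}^2\le\Phi\le\sum_Ay_{a'}^2+\theta^2\Phi.$$
It follows that
$$\sum_Ey^2\le\sum_{E^g}y^2+5\theta\Phi.$$
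Exchanging $a$ and $a'$ gives the same bound for $g^{-1}$. The measure $\sigma:=2Ny^2/\Phi$ on $A$ has total mass at least $N$, and hence an atom of mass at least $1$. It satisfies \eqref{eqn:Hall}, because $10\theta N=\eps$.

Lemma \ref{lemma:clusters} now gives a point $m$ with $d(a'a^{-1}m,m)\le3$ for all typical $a,a'$. Fixing one typical $a$, if there is any, we get
$$Q(X_i,3)\ge\P(X_i\text{ is typical}).$$
The claim follows from \eqref{eqn:typical} on letting $\|y\|^2\to\Phi_i$.
\end{proof}

Summing Claim \ref{claim:step} over $i$, and using $1-s\le\log(1/s)$, we obtain
$$\sum_{i=1}^n\big(1-Q(X_i,3)\big)\le\theta^{-2}\log\frac{\Phi_0}{\Phi_n}\ll\rho^{-6}\log\frac2\rho\ll\rho^{-7}.$$
As $u_0$ and $v_0$ were arbitrary, Theorem \ref{theorem:normed} follows. \qed

\begin{problem}
Does Theorem \ref{theorem:normed} hold with exponent $1/2$, possibly with $3$ replaced by a larger constant?
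\end{problem}

\end{document}
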